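\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[british]{babel}
\usepackage[a4paper, margin=2.5cm]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Expanders with almost linear size-Ramsey number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that there are $3$-regular Ramanujan graphs with $n$ vertices and
logarithmic girth whose size-Ramsey number is $n^{1+o(1)}$ for any fixed number
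of colours. Binomial random hosts cannot give an exponent below $4/3$ for any
$3$-regular graph. More generally, the bound $n^{1+o(1)}$ holds for every
bounded-degree Cayley graph of a finite linear group of bounded dimension and
characteristic. The host is an explicit inclusion graph of subspaces, and the
main step is to prove that regular subgraphs of this host remain regular on
almost all members of a family of small complete bipartite subgraphs.
\end{abstract}

\section{Introduction}

A graph $G$ is \emph{$r$-Ramsey} for a graph $H$ if, however the edges of $G$
are coloured with $r$ colours, some colour class contains $H$. The
\emph{size-Ramsey number} $\hat r(H;r)$, introduced by Erd\H{o}s, Faudree,
Rousseau, and Schelp~\cite{EFRS}, is the least number of edges in such a
\emph{host} $G$. This paper is about the question of which bounded-degree graphs
have a host that is not much larger than the graph itself.

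Linear hosts exist for paths~\cite{Beck}, bounded-degree trees~\cite{FP}, graphs
of bounded degree and treewidth~\cite{Berger,KLWY}, and logarithmically long
subdivisions of bounded-degree graphs~\cite{DKNlong}. For bounded degree and
treewidth $w$, there is a host with $O(nw\log n)$ edges~\cite{DKMPS}, where $n$
is the number of vertices of $H$. On the other hand, R\"odl and
Szemer\'edi~\cite{RS} found graphs of maximum degree three with superlinear
size-Ramsey number, and Tikhomirov~\cite{Tik} raised their bound to
$ne^{c\sqrt{\log n}}$. R\"odl and Szemer\'edi conjectured that some such graphs
need $n^{1+c}$ edges. We refer to Conlon's survey~\cite{Conlon} for more on this
problem.

The known linear and almost linear bounds for bounded-degree graphs all concern
graphs with balanced separators of order $o(n)$. Subdividing every edge a
bounded number of times gives an exponent close to one~\cite{DKNshort}, but the
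exponent tends to one only as the expansion tends to zero. Expanders are
therefore natural candidates for the conjecture of R\"odl and Szemer\'edi. We
show that even optimal expansion does not force a polynomial gap. Recall that a
connected $d$-regular graph is \emph{Ramanujan} if its eigenvalues other than
$\pm d$ have absolute value at most $2\sqrt{d-1}$.

\begin{theorem}\label{thm:ramanujan}
There is an infinite family of $3$-regular Ramanujan graphs $H$, of girth at
least $\frac23\log_2 n$ where $n=|V(H)|$, such that
$\hat r(H;r)=n^{1+o(1)}$ for every fixed $r$.
\end{theorem}

For comparison, the bound $n^{5/3+o(1)}$ of Kohayakawa, R\"odl, Schacht, and
Szemer\'edi~\cite{KRSS} for graphs of maximum degree three was lowered to
$O(n^{8/5})$ by Conlon, Nenadov, and Truji\'c~\cite{CNT} and, for two colours,
to $n^{3/2+o(1)}$ by Dragani\'c and Petrova~\cite{DP}. Campos, Dahia, Marciano,
and Mota~\cite{CDMM} recently obtained the last bound for any number of colours.
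Their Theorem~1.3 also gives $n^{4/3+o(1)}$ when the girth tends to infinity, as
it does in Theorem~\ref{thm:ramanujan}. The exponent $4/3$ is a barrier in two
ways. The expected number of copies of a $3$-regular $H$ in $G_{N,\rho}$ is at
most $(N\rho^{3/2})^n$, so a binomial random graph with $o(n^{4/3})$ edges is
unlikely to contain $H$ at all. Moreover, any graph containing all $n$-vertex
graphs of maximum degree three has $\Omega(n^{4/3})$ edges~\cite{ACKRRS}. As
noted in~\cite{CNT}, a smaller host must therefore use something specific about
$H$.

What we use is linear algebra. Call a finite graph \emph{$(k,s)$-affine over a
field $\K$} if its vertices are elements of $\K^k$ and there is a set $S$ of at
most $s$ invertible affine maps of $\K^k$ such that every edge has the form
$\{x,\sigma(x)\}$ with $\sigma\in S$. Such a graph has maximum degree at most
$2s$.

\begin{theorem}\label{thm:affine}
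For all $k,s,r\in\N$ and $\delta>0$, there exist $c,n_0>0$ such that the
following holds. If $H$ has $n\ge n_0$ vertices and is $(k,s)$-affine over a
field of characteristic $p$, where $0<p\le n^c$, then
$\hat r(H;r)\le n^{1+\delta}$.
\end{theorem}

A Cayley graph of a finite subgroup of $\mathrm{GL}_k(\K)$ with $s$ generators
is $(k^2,s)$-affine. Thus, for fixed $k$, $p$, and $r$, \emph{every}
bounded-degree Cayley graph of a subgroup of $\mathrm{GL}_k(p^j)$ has
size-Ramsey number $n^{1+o(1)}$, whatever its generators. The same is true of
$\mathrm{PGL}_k(p^j)$, which embeds in $\mathrm{GL}_{k^2}(p^j)$. This covers the
Ramanujan graphs of Morgenstern~\cite{Mor} and the $1$-skeleta of the Ramanujan
complexes of Lubotzky, Samuels, and Vishne~\cite{LSV}. In particular,
Morgenstern~\cite[Theorem~5.13]{Mor} constructs, for infinitely many $j$, a
$3$-regular Ramanujan Cayley graph of $\mathrm{SL}_2(2^j)$ with girth at least
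$\frac23\log_2n$, so Theorem~\ref{thm:affine} implies
Theorem~\ref{thm:ramanujan}.

The proof uses only the following property of affine graphs.

\begin{definition}\label{def:rep}
An \emph{$(\eps,L)$-representation} of a graph $H$ over $\F_p$ is a family
$(V_x)_{x\in V(H)}$ of subspaces of a vector space over $\F_p$, all of the same
dimension $m$, where $1\le m\le L$, such that
\begin{enumerate}[label=(R\arabic*), leftmargin=3em]
\item\label{R1} $\dim(V_x\cap V_y)\ge(1-\eps)m$ for every edge $xy$;
\item\label{R2} for every $x$, at most $p^L$ vertices $y$ satisfy
$\dim(V_x\cap V_y)>\eps m$.
\end{enumerate}
\end{definition}

This is modelled on Yu's property~A~\cite{Yu}, which asks for finite sets with
similar intersections and which no family of bounded-degree expanders has.
Replacing sets by subspaces follows Elek's notion of amenability for
algebras~\cite{Elek}. Our main result is that a single small host works for all
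graphs with a good representation.

\begin{theorem}\label{thm:main}
For all $\Delta,r\in\N$ and $\delta>0$, there exists $\eps>0$ such that, for
every $L\in\N$, there are $c,n_0>0$ with the following property. For every
$n\ge n_0$ and every prime $p\le n^c$, there is a graph $G$ with at most
$n^{1+\delta}$ edges such that, in any $r$-colouring of its edges, one colour
class contains every graph with at most $n$ vertices and maximum degree at most
$\Delta$ which has an $(\eps,L)$-representation over $\F_p$.
\end{theorem}

These results do not decide the conjecture of R\"odl and Szemer\'edi. They do
show that it cannot be proved from the girth and spectral gap of $H$ alone.

Section~\ref{sec:overview} outlines the argument. Section~\ref{sec:prelim}
contains the facts we need about subspaces, including the inheritance lemma. In
Section~\ref{sec:lists}, we define the host and prove an embedding lemma for it.
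Theorems~\ref{thm:affine} and~\ref{thm:main} are proved in
Section~\ref{sec:proof}, and Section~\ref{sec:concluding} discusses what remains
open.

\section{Overview of the proof}\label{sec:overview}

The vertices of the host are the subspaces of $\F_q^{2m}$ of a few prescribed
dimensions, all slightly below $m$, and two of them are adjacent if one contains
the other. Here $m$ is a large constant and $q$ is a small power of $n$. Since
the dimensions are close together, the degrees are a small power of the number
of vertices.

This graph has many complete bipartite subgraphs: if
$A\subset B\subseteq A'\subset B'$, then every subspace between $A$ and $B$ lies
in every subspace between $A'$ and $B'$. We call such sets of subspaces
\emph{lists}. Given a colouring, we first find $\Delta+1$ large vertex sets
between which one colour is dense and regular. We then show that all but a
polynomially small proportion of the pairs of nested lists inherit this
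regularity. If we can give each vertex of $H$ a list so that every edge receives
such a \emph{good} pair and the lists rarely overlap, then $H$ can be embedded
greedily, as in a dense graph.

To choose the lists, we apply a random linear map to the representation of $H$.
By~\ref{R1}, this can be done so that every edge receives a uniformly random
pair of nested lists. A small proportion of the vertices will be \emph{faulty},
in that one of their pairs is not good. We cannot simply resample the lists at
these vertices, as they would no longer be nested with those of their
neighbours.

Instead, we take many independent random maps and interpolate between them, one
dimension at a time. This gives a bounded sequence of \emph{levels}, each an
assignment of lists to all of $H$, such that the two ends of an edge may use
consecutive levels. By~\ref{R2}, the vertices that are faulty at some level form
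small, well-separated clusters, and each cluster has a level at which it has no
faults. We move each cluster to its own level and use the fault-free region
around it to return to level zero.

\section{Preliminaries}\label{sec:prelim}

In this section and the next, we work in $\F_q^M$, where $M$ is fixed and the
prime power $q$ tends to infinity. Asymptotic estimates may depend on $M$ and on
the other fixed parameters, but are uniform in all functions and colourings.

An \emph{$a$-space} is a subspace of dimension $a$, and a \emph{point} is a
$1$-space. An \emph{$(a,b)$-flag} is a pair $(U,W)$ consisting of an $a$-space
$U$ and a $b$-space $W\supseteq U$. We write $\E$ for a uniform average, so
that, for example, $\E_{P,P'\subseteq W}$ averages over two independent points
of $W$. A function is \emph{bounded} if it takes values in $[-1,1]$.

For $1\le a\le M-2$ and subspaces $A\subset B$ of dimensions $a-1$ and $a+2$,
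the \emph{list} $[A,B]$ is the set of the $q^2+q+1$ many $a$-spaces between $A$
and $B$. A pair of lists $([A,B],[A',B'])$ is \emph{nested} if $B\subseteq A'$.

\subsection{Sampling and regularity}

We start with the standard spectral estimate for inclusion of subspaces.

\begin{lemma}\label{lem:mixing}
Let $0\le a<b\le M$ and let $(U,W)$ be a uniformly random $(a,b)$-flag. Then,
for all real functions $g$ and $h$,
\[
\big|\E\, g(U)h(W)-\E g\,\E h\big|\le q^{-1/2}\big(\E g^2\,\E h^2\big)^{1/2}.
\]
In particular, $\E_{U\subseteq W}\,g(U)$ has variance at most $\E g^2/q$ and
$\E_{W\supseteq U}\,h(W)$ has variance at most $\E h^2/q$.
\end{lemma}

\begin{proof}
The case $a=0$ is trivial. By composing averaging operators, we may assume that
$b=a+1$. Write $[j]=(q^j-1)/(q-1)$. If $N$ is the inclusion matrix, then
$NN^{\mathsf T}-[M-a]I$ is the adjacency matrix of the Grassmann graph on
$a$-spaces. This graph is connected, and its eigenvalues are
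$q^{j+1}[a-j][M-a-j]-[j]$ for $0\le j\le\min\{a,M-a\}$
\cite[Theorem~9.3.3]{BCN}. The two largest eigenvalues of $NN^{\mathsf T}$ are
therefore $[M-a][a+1]$ and $q[M-a-1][a]$, and the second is at most $1/q$ times
the first.
\end{proof}

\begin{lemma}\label{lem:sampling}
If $g$ is a bounded function on $a$-spaces and $\cL$ is a uniformly random list
of $a$-spaces, then $\E_{U\in\cL}\,g(U)$ has mean $\E g$ and variance at most
$2/q$.
\end{lemma}

\begin{proof}
Let $\cL=[A,B]$. The conditional mean given $A$ is $\E_{U\supseteq A}\,g(U)$,
which has variance at most $1/q$ by Lemma~\ref{lem:mixing}. The conditional
variance given $A$ is at most $1/q$, by the same lemma applied to
$(1,3)$-flags in $\F_q^M/A$.
\end{proof}

We also need a simple weighted form of the cylinder regularity lemma of Duke,
Lefmann, and R\"odl~\cite{DLR}.

\begin{lemma}\label{lem:cylinder}
For all $t,r\in\N$ and $\eta\in(0,1)$, there exists $\gamma>0$ such that the
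following holds. Let $\cV_1,\dotsc,\cV_t$ be non-empty finite sets and suppose
that, for each $i<j$, we are given $r$ functions
$\cV_i\times\cV_j\to[0,1]$. Then there are $X_i\subseteq\cV_i$ with
$|X_i|\ge\gamma|\cV_i|$ such that, whenever $i<j$, $S\subseteq X_i$,
$T\subseteq X_j$, $|S|\ge\eta|X_i|$, and $|T|\ge\eta|X_j|$, the averages of each
of these functions on $S\times T$ and on $X_i\times X_j$ differ by at most
$\eta$.
\end{lemma}

\begin{proof}
Start with $X_i=\cV_i$, and let $\Phi\in[0,rt^2]$ be the sum of the squared
averages of all the functions on the corresponding sets $X_i\times X_j$. Suppose
that $S$ and $T$ violate the conclusion. Replace $X_i$ by either $S$ or
$X_i\setminus S$, with probability proportional to size, and independently do
the same with $X_j$ and $T$. Every average keeps its expectation and one has
variance at least $\eta^4$, so the expected increase in $\Phi$ is at least
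$\eta^4$. Outcomes of probability less than $\lambda=\eta^4/(8rt^2)$ contribute
at most $\eta^4/2$ to this. Hence, some outcome increases $\Phi$ by at least
$\eta^4/2$ and retains at least a $\lambda$-proportion of each set. We can
repeat this at most $2rt^2/\eta^4$ times.
\end{proof}

\subsection{Regularity inheritance}

If $f$ is a real function on a non-empty finite set $\mathcal F$ of pairs, its
\emph{cut norm} is
\[
\|f\|=\max\big\{\E_{(U,W)\in\mathcal F}\,f(U,W)g(U)h(W):
g,h\text{ bounded}\big\}.
\]
The cut norm of a restriction of $f$ is always computed by averaging over the
restricted domain. The next lemma is the key property of our host.

\begin{lemma}\label{lem:inheritance}
Let $a\ge1$ and $a+3\le b\le M-2$. For every $\alpha\in(0,1)$, there exists
$\beta>0$ such that, if $f$ is a bounded function on $(a,b)$-flags with
$\|f\|\le\beta$, then
\[
\big\|f|_{\cL\times\cL'}\big\|\le\alpha
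\]
for all but an $O(q^{-1/10})$-proportion of the nested pairs $(\cL,\cL')$ of
lists of $a$-spaces and $b$-spaces.
\end{lemma}

Equivalently, correlation with product functions on many small pieces implies
correlation with a single product function. This is similar in spirit to the
low-soundness agreement theorems for buildings of Dikstein and Dinur~\cite{DD}
and Bafna, Lifshitz, and Minzer~\cite{BLM}, although we do not use their
results. Our proof counts $4$-cycles, as Conlon, Fox, and Zhao~\cite{CFZ} do to
prove inheritance in jumbled graphs.

Call a function $\mu$ on points a \emph{weight} if $0\le\mu\le q^{1/10}$ and
$\E\mu=1$. For a subspace $W$, let $\bar\mu(W)=\E_{P\subseteq W}\,\mu(P)$. If
$W$ is a uniformly random subspace of a given dimension at least two, then
Lemma~\ref{lem:mixing} gives
\begin{equation}\label{eq:weight}
\E_W(\bar\mu(W)-1)^2\le q^{-9/10}.
\end{equation}
We will also use that, for $j\le b$, the distribution of $j$ independent points
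in a random $b$-space is within total variation distance $O(1/q)$ of that of $j$
independent points in $\F_q^M$. Indeed, in both cases the points are linearly
independent with probability $1-O(1/q)$, and are uniform subject to this.

\begin{lemma}\label{lem:codegree}
Let $4\le b\le M$, let $\mu$ be a weight, and let $h$ be a bounded function on
$(1,b)$-flags. Put $\kappa(P,P')=\E_{W\supseteq P+P'}\,h(P,W)h(P',W)$. Then
there is a bounded function $u$ on points such that
\[
\Big(\E_{P,P'}\,\mu(P)\mu(P')\kappa(P,P')^2\Big)^4
\le\E_W\big|\E_{P\subseteq W}\,\mu(P)u(P)h(P,W)\big|+o(1).
\]
\end{lemma}

\begin{proof}
Conditioning on $P$ and $P'$ shows that, for every function $F$,
\begin{equation}\label{eq:swap}
\E_W\E_{P,P'\subseteq W}\,F(P,P')h(P,W)h(P',W)
=\E_{P,P'}\,F(P,P')\kappa(P,P')+O\big(\max|F|/q\big).
\end{equation}
For a subspace $W$, define
\[
T(W)=\E_{P_1,\dotsc,P_4\subseteq W}\prod_{i=1}^4\mu(P_i)\kappa(P_i,P_{i+1}),
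\qquad P_5=P_1.
\]
This is the trace of the fourth power of the symmetric operator with kernel
$\sqrt{\mu(P)\mu(P')}\,\kappa(P,P')$ on the points of $W$, with the uniform
probability measure. That operator therefore has norm at most $T(W)^{1/4}$.

Let $\tau=\E_{P,P'}\,\mu(P)\mu(P')\kappa(P,P')^2\le1$ and apply~\eqref{eq:swap}
with $F(P,P')=\mu(P)\mu(P')\kappa(P,P')$. Since $\sqrt\mu\,h(\cdot,W)$ has
squared norm at most $\bar\mu(W)$, H\"older's inequality and~\eqref{eq:weight}
give
\[
\tau\le\E_W\,T(W)^{1/4}\bar\mu(W)+o(1)
\le(1+o(1))\big(\E_WT(W)\big)^{1/4}+o(1).
\]
As $b\ge4$, we have $\E_WT(W)=T(\F_q^M)+O(q^{4/10-1})$, so
$\tau^4\le T(\F_q^M)+o(1)$. Fixing the best choice of $P_3$ and $P_4$, we obtain
bounded functions $u$ and $v$ with
\[
\tau^4\le\E_{P,P'}\,\mu(P)u(P)\,\mu(P')v(P')\,\kappa(P,P')+o(1).
\]
By~\eqref{eq:swap}, the right-hand side is $\E_W\,h_u(W)h_v(W)+o(1)$, where
$h_u(W)=\E_{P\subseteq W}\,\mu(P)u(P)h(P,W)$ and $h_v$ is defined similarly.
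Both $|h_u|$ and $|h_v|$ are at most $\bar\mu$, so~\eqref{eq:weight} bounds this
by $\E_W|h_u(W)|+o(1)$.
\end{proof}

For a function $f$ on $(a,b)$-flags and a subspace $A$, let $f_A$ be the
restriction of $f$ to the flags $(U,W)$ with $A\subseteq U$. We regard it as a
function on flags in $\F_q^M/A$.

\begin{lemma}\label{lem:point}
Let $2\le a<b\le M$, $b\ge4$, and $\alpha\in(0,1)$, and let $q$ be sufficiently
large. If $f$ is a bounded function on $(a,b)$-flags with
$\|f\|\le\alpha^{32}/2$, then $\|f_P\|\le\alpha$ for all but at most a
$q^{-1/10}$-proportion of the points $P$.
\end{lemma}

\begin{proof}
Suppose not. Then the indicator function of $\{P:\|f_P\|>\alpha\}$, scaled to
have mean one, is a weight $\mu$. By the definition of the cut norm, there is a
bounded function $g(P,U)$ such that
\[
h(P,W)=\E_{U:\,P\subseteq U\subseteq W}\,f(U,W)g(P,U)
\]
satisfies $\E_{W\supseteq P}|h(P,W)|>\alpha$ whenever $\mu(P)>0$. Hence,
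\[
\alpha^2\le\E_W\E_{P\subseteq W}\,\mu(P)h(P,W)^2
=\E_{(U,W)}\,f(U,W)\,\E_{P\subseteq U}\,\mu(P)g(P,U)h(P,W),
\]
and the Cauchy--Schwarz inequality gives
\[
\alpha^4\le\E_{(U,W)}\E_{P,P'\subseteq U}\,
\mu(P)\mu(P')\,g(P,U)g(P',U)\,h(P,W)h(P',W).
\]
The terms with $P=P'$ contribute $O(q^{1/5-1})$. Given distinct $P$ and $P'$,
the pair $(U,W)$ is a uniformly random flag in $\F_q^M/(P+P')$. By
Lemma~\ref{lem:mixing}, the conditional mean of the last four factors is then at
most $|\kappa(P,P')|+q^{-1/2}$, where $\kappa$ is as in
Lemma~\ref{lem:codegree}. It follows that
$\E\,\mu(P)\mu(P')|\kappa(P,P')|\ge\alpha^4-o(1)$, and so
$\E\,\mu(P)\mu(P')\kappa(P,P')^2\ge\alpha^8-o(1)$.

Lemma~\ref{lem:codegree} now yields a bounded $u$ with
\[
\alpha^{32}-o(1)\le\E_W\big|\E_{P\subseteq W}\,\mu(P)u(P)h(P,W)\big|
=\E_W\big|\E_{U\subseteq W}\,f(U,W)\varphi(U)\big|,
\]
where $\varphi(U)=\E_{P\subseteq U}\,\mu(P)u(P)g(P,U)$. Since
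$|\varphi|\le\bar\mu$ and $a\ge2$, \eqref{eq:weight} shows that truncating
$\varphi$ to $[-1,1]$ changes the right-hand side by $o(1)$. Thus,
$\|f\|\ge\alpha^{32}-o(1)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:inheritance}]
We may assume that $q$ is large. Let $\beta_0=(\alpha^4/3)^4$,
$\beta_{i+1}=\beta_i^{32}/2$, and $\beta=\beta_{a-1}$. Let $\cL=[A,B]$ and
$\cL'=[A',B']$ be a uniformly random nested pair. Expose $A$ one dimension at a
time, applying Lemma~\ref{lem:point} in each successive quotient. With
probability at least $1-(a-1)q^{-1/10}$, we have $\|f_A\|\le\beta_0$. We
condition on such an $A$ and pass to $\F_q^M/A$. Thus, we may assume that $a=1$,
$b\ge4$, and $\|f\|\le\beta_0$, and that $\cL$ is the set of points of the
$3$-space $B$.

Put
\[
\kappa(P,P')=\E_{W\supseteq P+P'}\,f(P,W)f(P',W),\qquad
\kappa'(P,P')=\E_{W\in\cL'}\,f(P,W)f(P',W),
\]
the latter for $P,P'\subseteq B$. Two applications of the Cauchy--Schwarz
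inequality give
\begin{equation}\label{eq:box}
\big\|f|_{\cL\times\cL'}\big\|^4\le\E_{P,P'\subseteq B}\,(\kappa')^2
\le2\,\E_{P\ne P'\subseteq B}\,\kappa^2
+2\,\E_{P\ne P'\subseteq B}\,(\kappa'-\kappa)^2+o(1).
\end{equation}
By Lemma~\ref{lem:codegree} with $\mu\equiv1$ and $h=f$, the mean of $\kappa^2$
over all pairs of distinct points is at most $\beta_0^{1/4}+o(1)$. Grouping
pairs by their span writes $\E_{P\ne P'\subseteq B}\,\kappa^2$ as the average of
a fixed bounded function over the $2$-spaces in $B$. By Lemma~\ref{lem:mixing}
and Chebyshev's inequality, it is at most $\alpha^4/3+o(1)$ with probability at
least $1-q^{-1/3}$.

Finally, choose distinct points $P,P'\subseteq B$ at random. Given only $P$ and
$P'$, the list $\cL'$ is a uniformly random list in $\F_q^M/(P+P')$. By
Lemma~\ref{lem:sampling}, the last average in~\eqref{eq:box} has expectation at
most $2/q$, so it is at most $q^{-1/2}$ with probability at least $1-2q^{-1/2}$.
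When both bounds hold, \eqref{eq:box} is at most $2\alpha^4/3+o(1)$.
\end{proof}

\section{Embedding through prescribed lists}\label{sec:lists}

Fix $\Delta,r\in\N$ and let $t$ be such that $K_t$ is $r$-Ramsey for
$K_{\Delta+1}$. Fix integers $1\le a_1<\dotsb<a_t\le M-2$ with
$a_{i+1}-a_i\ge3$, and let $\cV_i$ be the set of $a_i$-spaces in $\F_q^M$. Our
host is the graph $G=G_q(M;a_1,\dotsc,a_t)$ on $\cV_1\cup\dotsb\cup\cV_t$ in
which two subspaces are adjacent if one properly contains the other. A list of
$a_i$-spaces has \emph{type} $i$.

The following lemma reduces the search for a monochromatic copy of $H$ to the
choice of suitable lists.

\begin{lemma}\label{lem:embedding}
Let $q$ be sufficiently large. For every $r$-colouring of the edges of $G$,
there are a colour $\chi$, a set $I$ of $\Delta+1$ types, and a family of
\emph{good} nested pairs of lists with the following properties.
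\begin{enumerate}[(a)]
\item\label{emb-a} For all $i<j$ in $I$, all but an $O(q^{-1/10})$-proportion of
the nested pairs of lists of types $i$ and $j$ are good.
\item\label{emb-b} Let $H$ have maximum degree at most $\Delta$, and let each
$x\in V(H)$ be given a list $\cL_x$ with type in $I$. Suppose that the lists at
the ends of each edge form a good pair, in some order, and that, for each $x$,
at most $q$ vertices $y$ satisfy $\cL_x\cap\cL_y\ne\varnothing$. Then there is a
copy of $H$ in colour $\chi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\rho=(2r)^{-\Delta}/(2\Delta)$, and let $\gamma$ be given by
Lemma~\ref{lem:cylinder} with $\eta=\rho/2\le1/(8r)$. Put
$\alpha=\rho^2\gamma^2/(32r)$ and take $\beta$ small enough for
Lemma~\ref{lem:inheritance} to apply to every pair $(a_i,a_j)$ with $i<j$.

We first take a weak regularity partition in the sense of Frieze and
Kannan~\cite{FK}. Given partitions of the sets $\cV_i$ into \emph{cells}, a
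colour $\chi$, and $U\in\cV_i$, $W\in\cV_j$ with $i<j$, let $w_\chi(U,W)$ be the
proportion of the edges between the cells of $U$ and $W$ that have colour
$\chi$. If there are no such edges, put $w_\chi(U,W)=1/r$. Note that $w_\chi$ is
defined on non-adjacent pairs too, and that $\sum_\chi w_\chi=1$. Let
$f_\chi^{ij}$ be the indicator function of colour $\chi$ minus $w_\chi$, as a
function on $(a_i,a_j)$-flags. If $\|f_\chi^{ij}\|>\beta$, then this is
witnessed by two $\pm1$-valued functions, and refining the cells by their values
increases the mean of $w_\chi^2$ over these flags by at least $\beta^2$.
Refinement never decreases any such mean. We therefore reach partitions with
$O(1)$ cells for which $\|f_\chi^{ij}\|\le\beta$ for all $i$, $j$, and $\chi$.

Apply Lemma~\ref{lem:cylinder} to the functions $w_\chi$ to obtain
$X_1,\dotsc,X_t$. On each $X_i\times X_j$, some $w_\chi$ has average at least
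$1/r$. By the choice of $t$, there is a set $I$ of $\Delta+1$ types for which
the same colour $\chi$ works for all pairs. Now split each cell of $\cV_i$
according to membership of $X_i$, without changing $w_\chi$.

Call a list of type $i$ \emph{typical} if each cell has the same density in the
list as in $\cV_i$, up to an additive error of $q^{-1/3}$. Call a nested pair
$(\cL,\cL')$ with types $i<j$ in $I$ \emph{good} if both lists are typical and
$\|f_\chi^{ij}|_{\cL\times\cL'}\|\le\alpha$. Part~\ref{emb-a} follows from
Lemmas~\ref{lem:sampling} and~\ref{lem:inheritance}.

We claim that a good pair has the following property.
\begin{equation}\label{eq:dense}
\begin{minipage}{0.85\textwidth}
If $S\subseteq\cL\cap X_i$ and $T\subseteq\cL'\cap X_j$ each contain at least a
$\rho$-proportion of these sets, then at least $|S||T|/(2r)$ edges between $S$
and $T$ have colour $\chi$.
\end{minipage}
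\end{equation}
By typicality, $|S|\ge\rho\gamma|\cL|/2$, and there is a set $S^*\subseteq X_i$
such that $|S^*\cap Q|/|\cV_i|=|S\cap Q|/|\cL|+o(1)$ for every cell $Q$. In
particular, $|S^*|\ge\eta|X_i|$. Define $T^*$ in the same way. As $w_\chi$ is
constant on pairs of cells, its average on $S\times T$ is within $o(1)$ of its
average on $S^*\times T^*$, which is at least $1/r-\eta$. All pairs in
$\cL\times\cL'$ are edges of $G$, so the density of colour $\chi$ between $S$
and $T$ is at least
\[
\frac1r-\eta-\frac{\alpha}{(\rho\gamma/2)^2}-o(1)\ge\frac3{4r}-o(1).
\]
This proves~\eqref{eq:dense}.

For~\ref{emb-b}, we use the greedy procedure of Chv\'atal, R\"odl, Szemer\'edi,
and Trotter~\cite{CRST}. Every vertex will be mapped into its own list, so at
most $q$ elements of any $\cL_x$ are ever occupied. Isolated vertices can
therefore be placed at the end. For any other vertex $x$, with a list of type
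$i$, put $N_x=\cL_x\cap X_i$, so that $|N_x|\ge\gamma q^2/2$.

We maintain the following invariant: if $y$ is not yet embedded and has $\ell$
embedded neighbours, then the set $C_y$ of elements of $N_y$ joined in colour
$\chi$ to all their images has order at least $(2r)^{-\ell}|N_y|$. Suppose that
$x$ is to be embedded next. For each unembedded neighbour $y$ of $x$,
\eqref{eq:dense} shows that fewer than $\rho|N_x|$ elements of $N_x$ send fewer
than $|C_y|/(2r)$ edges of colour $\chi$ to $C_y$. Since
$|C_x|\ge2\Delta\rho|N_x|$, discarding these leaves at least
$\rho\gamma q^2/2>q$ elements of $C_x$. We map $x$ to an unoccupied one.
\end{proof}

\section{Proofs of Theorems~\ref{thm:affine} and~\ref{thm:main}}
\label{sec:proof}

We first construct representations of affine graphs. Together with
Theorem~\ref{thm:main}, applied with $\Delta=2s$, the next lemma gives
Theorem~\ref{thm:affine}. The underlying fact is that, although the maps in $S$
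may generate a group of exponential growth, their coefficients generate an
algebra of polynomial growth.

\begin{lemma}\label{lem:representation}
For all $k,s\in\N$ and $\eps\in(0,1)$, there exists $L$ such that every
$(k,s)$-affine graph over a field $\K$ of characteristic $p>0$ has an
$(\eps,L)$-representation over $\F_p$.
\end{lemma}

\begin{proof}
All dimensions in this proof are over $\F_p$. Choose $\ell$ with
$(k/(k+1))^\ell\le\eps$ and put $\xi=\eps/\ell$. The maps in $S$ and their
inverses have at most $h=2s(k^2+k)$ coefficients in total. Let
$R_j\subseteq\K$ be the span of the monomials of degree at most $j$ in these
coefficients. Then $1\le\dim R_j\le(j+1)^h$, so
$\dim R_{j+1}\le(1+\xi)\dim R_j$ for some $j$ bounded in terms of $h$ and $\xi$.
Write $R=R_{j+1}$, $R^-=R_j$, and $m_0=(k+1)\dim R$.

For a vertex $x=(x_1,\dotsc,x_k)$, define the subspace
\[
U_x=R+Rx_1+\dotsb+Rx_k\subseteq\K,
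\]
and define $U_x^-$ in the same way from $R^-$. To equalise the dimensions, take
new independent vectors $e_1,\dotsc,e_{m_0}$, common to all vertices, and put
$W_x=U_x\oplus\langle e_1,\dotsc,e_{m_0-\dim U_x}\rangle$. Then
\begin{equation}\label{eq:pad}
m_0-\dim(W_x\cap W_y)=\max\{\dim U_x,\dim U_y\}-\dim(U_x\cap U_y).
\end{equation}

If $xy$ is an edge, then each $x_i$ is a linear combination of
$1,y_1,\dotsc,y_k$ with coefficients in $R_1$. Hence,
$U_x^-\subseteq U_x\cap U_y$, and $U_x^-$ has codimension at most
$(k+1)\dim(R/R^-)\le\xi m_0$ in $U_x$. The same holds with $x$ and $y$
interchanged, so~\eqref{eq:pad} gives $\dim(W_x\cap W_y)\ge(1-\xi)m_0$.

Now fix $x$. At most $p^{2km_0}$ vertices $y$ have all their coordinates of the
form $u/v$ with $u\in U_x$ and $v\in R\setminus\{0\}$. Any other $y$ has a
coordinate $y_i\ne0$ with $Ry_i\cap U_x=\{0\}$. Then $U_x\cap U_y$ has
codimension at least $\dim R$ in $U_y$, and~\eqref{eq:pad} gives
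$\dim(W_x\cap W_y)\le km_0/(k+1)$.

Finally, let $V_x=W_x^{\otimes\ell}$. Since
$V_x\cap V_y=(W_x\cap W_y)^{\otimes\ell}$ and $(1-\xi)^\ell\ge1-\eps$, this is
an $(\eps,L)$-representation for any $L\ge\max\{m_0^\ell,2km_0\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\delta\le1$. Let $t$ be as in Section~\ref{sec:lists}, put
$\zeta=\delta/10$, and let $\eps$ be the reciprocal of an integer, with
$2(25\Delta)^t\eps\le\zeta$. Given $L$, choose a multiple $m$ of $L!/\eps$ with
$(\zeta-\zeta^2)m^2\ge5$, and set
\[
d=\eps m,\qquad m'=m-d,\qquad K=100m^2,\qquad J=(K-1)m'.
\]
Put $d_i=(25\Delta)^{t+1-i}d$ for $1\le i\le t+1$ and $a_i=m'-d_i$ for
$1\le i\le t$. Then $(1-\zeta)m\le a_i\le m$ and $a_{i+1}-a_i\ge3$. Implied
constants below depend only on these parameters and on $\Delta$ and $r$.

Let $q$ be the least power of $p$ with $q^{(1-\zeta)m^2}\ge n$, and let
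$G=G_q(2m;a_1,\dotsc,a_t)$. Since $p\le n^c\le q^{cm^2}$, we may choose $c$ so
small that $p^{2m^2}\le n^{\delta/2}$ and
\[
C:=p^{(Km)^2+L}\le q^{1/100}.
\]
There are $O(q^{b(2m-b)+a(b-a)})$ many $(a,b)$-flags in $\F_q^{2m}$. Hence, for
large $n$,
\[
e(G)=O\big(q^{(1+\zeta)m^2}\big)
=O\big(p^{2m^2}n^{(1+\zeta)/(1-\zeta)}\big)\le n^{1+\delta}.
\]
We also have
\begin{equation}\label{eq:size}
|\cV_i|\ge q^{a_i(2m-a_i)}\ge q^{(1-\zeta^2)m^2}\ge nq^5.
\end{equation}

Fix an $r$-colouring of $G$, and take $\chi$, $I$, and the good pairs from
Lemma~\ref{lem:embedding}. Let $H$ be any graph as in the statement. We show
that it appears in colour $\chi$. Give each vertex of $H$ a type in $I$ so that
adjacent vertices have different types. Replacing each $V_x$ by a direct sum of
copies of itself, we may assume that the representation has dimension $m$. We
may also assume that its ambient space is finite-dimensional.

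\medskip\noindent\textbf{Independent subspaces.}
For a sequence $\mathbf x=(x_1,\dotsc,x_i)$ of at most $K$ vertices, let
\[
D(\mathbf x)=\big\{y\in V(H):
\dim\big(V_y\cap(V_{x_1}+\dotsb+V_{x_i})\big)>d\big\}.
\]
This set contains $x_1,\dotsc,x_i$. The sum has at most $p^{(Km)^2}$ subspaces
and, by~\ref{R2}, each of dimension greater than $d$ occurs as the intersection
for at most $p^L$ vertices $y$. Thus, $|D(\mathbf x)|\le C$.

Call $\mathbf x$ \emph{free} if $x_{j+1}\notin D(x_1,\dotsc,x_j)$ for all
$1\le j<i$. Call a free sequence \emph{local} if, in addition, each $x_{j+1}$ is
within distance $J$ of $D(x_1,\dotsc,x_j)$ in $H$. Any set of more than $C$
vertices contains a free sequence of length $K$. As $H$ has bounded degree,
there are $O(nC^K)$ local sequences.

Write $\widehat V=V\otimes_{\F_p}\F_q$ and let $E$ be the ambient space after
this extension of scalars, which preserves dimensions, sums, and intersections.
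For each $x$, choose a subspace $Y_x\subseteq\widehat V_x$ of codimension $d$
such that $Y_x\cap\widehat T=\{0\}$ for every subspace $T\subseteq V_x$ of
dimension at most $d$. This is possible because there are at most
$p^{m^2}\le C$ choices for $T$, and a random $Y_x$ fails for any one of them
with probability $O(1/q)$. The spaces $Y_x$ have dimension $m'$ and satisfy:
\begin{enumerate}[label=(Y\arabic*), leftmargin=3em]
\item\label{Y1} if $xy$ is an edge, then $\dim(Y_x\cap Y_y)\ge m-3d=m'-2d$;
\item\label{Y2} if $(x_1,\dotsc,x_i)$ is free, then the sum
$Y_{x_1}+\dotsb+Y_{x_i}$ is direct.
\end{enumerate}
Here~\ref{Y1} follows from~\ref{R1}. For~\ref{Y2}, apply the choice of
$Y_{x_{j+1}}$ to $T=V_{x_{j+1}}\cap(V_{x_1}+\dotsb+V_{x_j})$.

\medskip\noindent\textbf{Levels.}
Fix a complete flag in $E$. Its intersections with a subspace $Y$ form a
complete flag in $Y$, whose $i$-dimensional member we denote by $Y[i]$. If $xy$
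is an edge and $2d\le i\le m'$, then~\ref{Y1} shows that both $Y_x[i]$ and
$Y_y[i]$ contain $(Y_x\cap Y_y)[i-2d]$. Hence, for all $0\le i\le m'$,
\begin{equation}\label{eq:initial}
\dim(Y_x[i]\cap Y_y[i])\ge i-2d.
\end{equation}

Let $H^+$ be the graph on $V(H)\times\{0,\dotsc,J\}$ in which $(x,j)$ and
$(y,j')$ are adjacent if $xy\in E(H)$ and $|j-j'|\le1$. It has maximum degree at
most $3\Delta$. We give $(x,j)$ the type of $x$ and call $j$ its \emph{level}.

Let $E^*=E_1\oplus\dotsb\oplus E_K$ be a direct sum of $K$ copies of $E$, and
write $Y^{(u)}$ for the copy of $Y$ in $E_u$. For $j=(u-1)m'+i$, where
$1\le u<K$ and $0\le i\le m'$, define the $m'$-space
\[
Z_{(x,j)}=Y_x[m'-i]^{(u)}\oplus Y_x[i]^{(u+1)}.
\]
The definition is consistent when $j$ has two such expressions. We call the $K$
levels $j=(u-1)m'$, $1\le u\le K$, \emph{stations}. At the $u$-th station,
$Z_{(x,j)}=Y_x^{(u)}\subseteq E_u$. The spaces $Z_{(x,j)}$ and $Z_{(x,j+1)}$
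share a hyperplane so, by~\eqref{eq:initial}, every edge $vw$ of $H^+$ satisfies
\begin{equation}\label{eq:close}
\dim(Z_v\cap Z_w)\ge m'-4d-1\ge m'-5d.
\end{equation}

Next, for each vertex $v$ of $H^+$, of type $i$, say, we choose subspaces
$A_v\subset B_v\subseteq Z_v$ of dimensions $a_i-1$ and $a_i+2$, such that
$B_v\subseteq A_w$ for every neighbour $w$ of higher type. We do this in
decreasing order of type. For each such $w$, the space $A_w$ has codimension at
most $d_{i+1}+1$ in $Z_w$. By~\eqref{eq:close}, $Z_v\cap A_w$ has codimension at
most $5d+d_{i+1}+1\le7d_{i+1}$ in $Z_v$. The intersection of $Z_v$ with all
these $A_w$ therefore has codimension at most $21\Delta d_{i+1}\le d_i-2$ in
$Z_v$. So it contains a suitable $B_v$, inside which we choose $A_v$
arbitrarily.

\medskip\noindent\textbf{A random linear map.}
Let $\Omega\colon E^*\to\F_q^{2m}$ be a uniformly random linear map. Its
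restrictions to subspaces whose sum is direct are independent. If $\Omega$ is
injective on $B_v$, put $\cL_v=[\Omega A_v,\Omega B_v]$. Otherwise, $\cL_v$ is
undefined.

Call $v\in V(H^+)$ \emph{faulty} if either $\Omega$ is not injective on $Z_v$,
or $(\cL_w,\cL_v)$ is not good for some neighbour $w$ of lower type. For such a
$w$, we have $A_w\subset B_w\subseteq A_v\subset B_v\subseteq Z_v$. Hence,
whether $v$ is faulty depends only on $\Omega|_{Z_v}$. This restriction is
injective with probability $1-O(1/q)$ and, conditioned on this, each
$(\cL_w,\cL_v)$ is a uniformly random nested pair of the relevant types. By
Lemma~\ref{lem:embedding}\ref{emb-a}, $v$ is faulty with probability
$O(q^{-1/10})$.

Call $x\in V(H)$ \emph{faulty} if $(x,j)$ is faulty for some $j$. This also has
probability $O(q^{-1/10})$. We claim that, with probability $1-o(1)$, all of the
following hold:
\begin{enumerate}[label=(P\arabic*), leftmargin=3em]
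\item\label{P1} no local sequence of length $K$ consists of faulty vertices;
\item\label{P2} for every local sequence $\mathbf x$, there is a station $j$
such that no $(y,j)$ with $y\in D(\mathbf x)$ is faulty;
\item\label{P3} for every list $\cL$, at most $C$ vertices $x\in V(H)$ have a
level $j$ for which $\cL_{(x,j)}$ is defined and meets $\cL$.
\end{enumerate}

Whether $x$ is faulty, and all the lists $\cL_{(x,j)}$, are determined by the
restriction of $\Omega$ to $Y_x^{(1)}\oplus\dotsb\oplus Y_x^{(K)}$.
By~\ref{Y2}, these restrictions are independent along any free sequence. Since
$n\le q^{m^2}$, $C^K\le q^{m^2}$, and $q^{-K/10}=q^{-10m^2}$, property~\ref{P1}
fails with probability $O(nC^Kq^{-K/10})=O(q^{-8m^2})$.

For~\ref{P2}, fix $\mathbf x$. The event that some vertex of $D(\mathbf x)$ is
faulty at the $u$-th station has probability $O(Cq^{-1/10})$ and depends only on
$\Omega|_{E_u}$. These $K$ events are independent, so~\ref{P2} fails with
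probability $O(nC^{2K}q^{-K/10})=O(q^{-7m^2})$.

For~\ref{P3}, fix $\cL$. Conditioned on being defined, $\cL_{(x,j)}$ is a
uniformly random list of its type. By~\eqref{eq:size}, it meets $\cL$ with
probability $O(q^4/(nq^5))$. If~\ref{P3} fails for $\cL$, then the vertices it
counts contain a free sequence of length $K$. There are $O(q^{2m^2})$ lists and
at most $n^K$ such sequences, so~\ref{P3} fails with probability
$O(q^{2m^2}n^K(nq)^{-K})=o(1)$.

This proves the claim. Fix a map $\Omega$ satisfying \ref{P1}--\ref{P3}.

\medskip\noindent\textbf{Avoiding the faults.}
Join two faulty vertices of $H$ if they are at distance at most $J$, and call
the components of the resulting graph \emph{clusters}. We claim that each
cluster $F$ is contained in $D(\mathbf x)$ for some local sequence $\mathbf x$.
Start with any $x_1\in F$. If $F\not\subseteq D(x_1,\dotsc,x_i)$, then, as $F$
meets this set, some $x_{i+1}\in F$ lies outside it but within distance $J$ of
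it. This extends the local sequence. By~\ref{P1}, the process stops before the
length reaches $K$, proving the claim.

By~\ref{P2}, each cluster $F$ has a station $j_F$ such that no $(x,j_F)$ with
$x\in F$ is faulty. Define
\[
j(x)=\max\big(\{0\}\cup\{j_F-\dist_H(x,F):F\text{ a cluster}\}\big)
\in\{0,\dotsc,J\}.
\]
Similar height functions are used in Lipschitz percolation~\cite{DDGHS}. We have
$|j(x)-j(y)|\le1$ for every edge $xy$, so $x\mapsto(x,j(x))$ embeds $H$ into
$H^+$. No vertex in the image is faulty. Indeed, if $x$ is not faulty, this is
true at every level. If $x$ lies in a cluster $F$, then all other clusters are
at distance more than $J$ from $x$, so $j(x)=j_F$.

Give each $x\in V(H)$ the list $\cL_{(x,j(x))}$. The lists at the ends of an
edge form a good pair, because the image of the end of higher type is not
faulty. By~\ref{P3}, each of these lists meets the lists of at most $C\le q$
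vertices. Lemma~\ref{lem:embedding}\ref{emb-b} now gives a copy of $H$ in colour
$\chi$. Since $\chi$ was chosen before $H$, this completes the proof.
\end{proof}

\section{Concluding remarks}\label{sec:concluding}

The host in Theorem~\ref{thm:main} is explicit, as randomness is used only to
find the embedding. All vertices in a class $\cV_i$ have the same degree so,
by~\eqref{eq:size}, the host also has maximum degree at most $n^\delta$.

Since one host serves all graphs with a representation over a given $\F_p$, the
lower bound for universal graphs~\cite{ACKRRS} shows that
Theorem~\ref{thm:main} with $\delta<1/3$ cannot apply to all graphs of maximum
degree three. Our method therefore cannot disprove the conjecture of R\"odl and
Szemer\'edi, and it gives no bound for random regular graphs. The lower bounds
in~\cite{RS,Tik} exploit the large number of graphs that have to be
accommodated. Theorem~\ref{thm:ramanujan} suggests that this, rather than
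expansion, is the relevant obstruction.

Two restrictions in our results deserve further study. The first is the bound on
the characteristic. The host is built over an extension of $\F_p$ whose order is
a small power of $n$, so we say nothing about Cayley graphs of
$\mathrm{PSL}_2(p)$ for large primes $p$, such as the Ramanujan graphs of
Lubotzky, Phillips, and Sarnak~\cite{LPS}. It would be interesting to know
whether Theorem~\ref{thm:affine} holds over every field.

The second is the factor $n^{o(1)}$. Our repair step relies on faults having
polynomially small probability, and for this we use lists of polynomial size.
We do not know whether some family of bounded-degree expanders has linear
size-Ramsey number.

{\small
\begin{thebibliography}{99}

\bibitem{ACKRRS} N.~Alon, M.~Capalbo, Y.~Kohayakawa, V.~R\"odl, A.~Ruci\'nski,
and E.~Szemer\'edi. Universality and tolerance. In \emph{Proc.\ 41st FOCS},
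14--21, 2000.

\bibitem{BLM} M.~Bafna, N.~Lifshitz, and D.~Minzer. Constant degree direct
product testers with small soundness. arXiv:2402.00850.

\bibitem{Beck} J.~Beck. On size Ramsey number of paths, trees, and circuits.~I.
\emph{J.\ Graph Theory}, 7:115--129, 1983.

\bibitem{Berger} S.~Berger, Y.~Kohayakawa, G.~S. Maesaka, T.~Martins,
W.~Mendon\c{c}a, G.~O. Mota, and O.~Parczyk. The size-Ramsey number of powers of
bounded degree trees. \emph{J.\ Lond.\ Math.\ Soc.}, 103:1314--1332, 2021.

\bibitem{BCN} A.~E. Brouwer, A.~M. Cohen, and A.~Neumaier.
\emph{Distance-Regular Graphs}. Springer, 1989.

\bibitem{CDMM} M.~Campos, G.~Dahia, J.~P. Marciano, and G.~O. Mota. Size-Ramsey
for bounded-degree graphs via containers. arXiv:2612.15401.

\bibitem{CRST} V.~Chv\'atal, V.~R\"odl, E.~Szemer\'edi, and W.~T. Trotter. The
Ramsey number of a graph with bounded maximum degree. \emph{J.\ Combin.\ Theory
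Ser.~B}, 34:239--243, 1983.

\bibitem{Conlon} D.~Conlon. Combinatorial theorems relative to sparse sets.
arXiv:2608.01525.

\bibitem{CFZ} D.~Conlon, J.~Fox, and Y.~Zhao. Extremal results in sparse
pseudorandom graphs. \emph{Adv.\ Math.}, 256:206--290, 2014.

\bibitem{CNT} D.~Conlon, R.~Nenadov, and M.~Truji\'c. The size-Ramsey number of
cubic graphs. \emph{Bull.\ Lond.\ Math.\ Soc.}, 54:2135--2150, 2022.

\bibitem{DD} Y.~Dikstein and I.~Dinur. Swap cosystolic expansion.
arXiv:2312.15325.

\bibitem{DDGHS} N.~Dirr, P.~W. Dondl, G.~R. Grimmett, A.~E. Holroyd, and
M.~Scheutzow. Lipschitz percolation. \emph{Electron.\ Commun.\ Probab.},
15:14--21, 2010.

\bibitem{DKMPS} N.~Dragani\'c, M.~Kaufmann, D.~Munh\'a Correia, K.~Petrova, and
R.~Steiner. Size-Ramsey numbers of structurally sparse graphs. arXiv:2307.12028.

\bibitem{DKNshort} N.~Dragani\'c, M.~Krivelevich, and R.~Nenadov. The
size-Ramsey number of short subdivisions. \emph{Random Structures Algorithms},
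59:68--78, 2021.

\bibitem{DKNlong} N.~Dragani\'c, M.~Krivelevich, and R.~Nenadov. Rolling
backwards can move you forward: on embedding problems in sparse expanders.
\emph{Trans.\ Amer.\ Math.\ Soc.}, 375:5195--5216, 2022.

\bibitem{DP} N.~Dragani\'c and K.~Petrova. Size-Ramsey numbers of graphs with
maximum degree three. \emph{J.\ Lond.\ Math.\ Soc.}, 111:e70116, 2025.

\bibitem{DLR} R.~A. Duke, H.~Lefmann, and V.~R\"odl. A fast approximation
algorithm for computing the frequencies of subgraphs in a given graph.
\emph{SIAM J.\ Comput.}, 24:598--620, 1995.

\bibitem{Elek} G.~Elek. The amenability of affine algebras. \emph{J.\ Algebra},
264:469--478, 2003.

\bibitem{EFRS} P.~Erd\H{o}s, R.~J. Faudree, C.~C. Rousseau, and R.~H. Schelp.
The size Ramsey number. \emph{Period.\ Math.\ Hungar.}, 9:145--161, 1978.

\bibitem{FP} J.~Friedman and N.~Pippenger. Expanding graphs contain all small
trees. \emph{Combinatorica}, 7:71--76, 1987.

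\bibitem{FK} A.~Frieze and R.~Kannan. Quick approximation to matrices and
applications. \emph{Combinatorica}, 19:175--220, 1999.

\bibitem{KLWY} N.~Kam\v{c}ev, A.~Liebenau, D.~R. Wood, and L.~Yepremyan. The
size Ramsey number of graphs with bounded treewidth. \emph{SIAM J.\ Discrete
Math.}, 35:281--293, 2021.

\bibitem{KRSS} Y.~Kohayakawa, V.~R\"odl, M.~Schacht, and E.~Szemer\'edi. Sparse
partition universal graphs for graphs of bounded degree. \emph{Adv.\ Math.},
226:5041--5065, 2011.

\bibitem{LPS} A.~Lubotzky, R.~Phillips, and P.~Sarnak. Ramanujan graphs.
\emph{Combinatorica}, 8:261--277, 1988.

\bibitem{LSV} A.~Lubotzky, B.~Samuels, and U.~Vishne. Explicit constructions of
Ramanujan complexes of type $\tilde A_d$. \emph{European J.\ Combin.},
26:965--993, 2005.

\bibitem{Mor} M.~Morgenstern. Existence and explicit constructions of $q+1$
regular Ramanujan graphs for every prime power $q$. \emph{J.\ Combin.\ Theory
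Ser.~B}, 62:44--62, 1994.

\bibitem{RS} V.~R\"odl and E.~Szemer\'edi. On size Ramsey numbers of graphs with
bounded degree. \emph{Combinatorica}, 20:257--262, 2000.

\bibitem{Tik} K.~Tikhomirov. On bounded degree graphs with large size-Ramsey
numbers. \emph{Combinatorica}, 44:9--14, 2024.

\bibitem{Yu} G.~Yu. The coarse Baum--Connes conjecture for spaces which admit a
uniform embedding into Hilbert space. \emph{Invent.\ Math.}, 139:201--240, 2000.

\end{thebibliography}
}

\end{document}
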